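# The Gibbons conjecture for the abelian Higgs model in every multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an entire solution of the self-dual abelian Higgs equations on $\mathbb R^n$ whose curvature grows at most polynomially. We prove that if its vortex set stays within bounded distance of a codimension-two plane, then it is the pull-back of a planar multi-vortex. This holds in every dimension and for every vortex number, with no assumption of stability or on the energy density. It answers a question of De Philippis, Halavati and Pigati; the case of unit density was known. We also allow the distance to grow, and we extend the unit-density rigidity theorem to all multiplicities.

## 1. Introduction

Let $n\ge3$ and $m=n-2$, and write $x=(y,z)\in\mathbb R^2\times\mathbb R^m$. For $u:\mathbb R^n\to\mathbb C$ and a real one-form $A$, put
$$\nabla=d-\mathrm iA,\qquad F=dA,\qquad w=\tfrac12(1-|u|^2),\qquad e=|\nabla u|^2+|F|^2+w^2 .$$
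Here $|F|^2=\sum_{k<l}F_{kl}^2$, and we write $\langle a,b\rangle=\operatorname{Re}(a\bar b)$. A *solution* is a smooth pair on $\mathbb R^n$ satisfying the Euler–Lagrange equations of $\int e$:
$$\nabla^*\nabla u=wu,\qquad d^*F=\langle\nabla u,\mathrm iu\rangle .$$

A solution is *tempered* if $\int_{B_R}|F|^2$ grows at most polynomially in $R$. It is *planar* if, up to a rotation and a gauge transformation, it is the pull-back of a finite-energy solution of the Bogomolny equations on $\mathbb R^2$,
$$\nabla_1u\pm\mathrm i\nabla_2u=0,\qquad F_{12}=\pm w .$$
Taubes showed that these are classified by the sign and by an arbitrary finite set of zeros with multiplicities [JT].

Fix any $\beta\in(0,1)$ and call $Z=\{|u|\le\beta\}$ the *vortex set*. With $\omega_m$ the volume of the unit $m$-ball, put
$$\Theta(x,r)=\frac1{\omega_mr^m}\int_{B_r(x)}e,\qquad \Theta=\limsup_{r\to\infty}\Theta(0,r).$$

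### Known results

Pigati and Stern [PS] proved that the energy concentrates on stationary integral varifolds of codimension two. De Philippis, Halavati and Pigati [DHP, Conjecture 1.8] proposed a Gibbons conjecture: a solution is planar if $\Theta=2\pi$ and $|u(y,z)|\to1$ as $|y|\to\infty$, uniformly in $z$. They proved that $0<\Theta\le2\pi+\tau_0(n)$ implies planarity when $n\le4$, and for local minimizers in all dimensions. Nguyen and Wang [NW] proved this implication for all solutions in all dimensions.

These theorems concern a single vortex sheet. Directly after their conjecture, the authors of [DHP] raise the case of higher multiplicity. They note that the analogous statement is false for the Ginzburg–Landau equation without magnetic field, which has helical solutions [DPMR], and they write: "It is not clear if such rigidity with higher multiplicity should be expected for the energy considered in the present work."

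Higher multiplicity has been studied under variational hypotheses. Badran [Ba] classified stable solutions with quadratic energy growth in $\mathbb R^4$; see also [M] for minimizers. To my knowledge, the question for general solutions has remained open.

### New results

**Theorem 1.** *Suppose a tempered solution satisfies*
$$Z\subset\{|y|\le c\log(2+|z|)+C_0\}$$
*for some $0\le c<1$ and some $C_0$. Then it is planar and, up to gauge, independent of $z$. In particular, this holds if $|u(y,z)|\to1$ as $|y|\to\infty$, uniformly in $z$.*

Nonplanar solutions do appear at the logarithmic scale. Badran and del Pino [BdP] constructed solutions in $\mathbb R^4$ concentrating along a catenoid, whose two ends are oppositely oriented.

If opposite orientations are excluded, faster growth can be allowed. Consider the condition
$$Z\subset\{|y|\le C(1+|z|)^\alpha\}\quad\text{for some }C.\tag{$H_\alpha$}$$
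For a tempered solution satisfying $(H_{1/2})$, the degree $N$ of $u(\cdot,z)$ at infinity is independent of $z$, and $\Theta\ge2\pi|N|$ (see §2).

**Theorem 2.** *Suppose a tempered solution satisfies $(H_\alpha)$ for every $\alpha>0$, and $\Theta=2\pi|N|$. Then it is planar and, up to gauge, independent of $z$.*

For $n\ge4$, no single exponent $\alpha>0$ suffices for all $N$; see §6.

The third theorem involves no reference plane. If $\Theta<\infty$, then $\Theta(x,r)$ is nondecreasing in $r$. When $Z\neq\emptyset$ we may therefore define
$$\Theta_*=\lim_{r\to\infty}\ \inf_{x\in Z}\Theta(x,r)\le\Theta .$$

**Theorem 3.** *There is $\tau=\tau(n)>0$ such that every solution with $0<\Theta<\infty$ and $\Theta\le(1+\tau)\Theta_*$ is planar.*

Every planar solution of positive energy has $\Theta=\Theta_*$, so Theorem 3 characterizes these solutions in all multiplicities. We always have $\Theta_*\ge2\pi$ (§5.1), so it contains the unit-density theorems of [DHP] and [NW].

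I do not determine the optimal constant $c$ in Theorem 1, or the optimal exponent for a fixed $N$ in Theorem 2.

### Method and credit

The starting point is an idea of Dong [Do] for harmonic maps between Kähler manifolds. He splits the energy into two nonnegative *partial energies* and uses stress-energy tensors to obtain a monotonicity formula for each. A partial energy that grows too slowly must then vanish, which gives a first-order equation.

Here the partial energies are the two Bogomolny defects $e_\pm$. Their monotonicity on cylinders, and the refined Modica inequality behind it, were established in the unit-density setting by Nguyen and Wang [NW]. They combine these with the excess decay of [DHP], which requires unit density. We replace excess decay by two arguments.

* The second moment $\int|y|^2e$ and the partial energy form a frequency function in the sense of Almgren and Gromov–Schoen [GS]. We use Gaussian weights as in [Po]. This forces a nonzero partial energy to grow like a power (§3).
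* The transverse trace of the stress-energy tensor dominates the *product* of the two partial energies, each smoothed by a Bessel kernel. This rules out vortices and antivortices coexisting in a thin tube (§4).

Theorem 3 is reduced to Theorem 1 by an improvement of flatness in the tradition of De Giorgi and Allard; compare [Wa, DHP].

## 2. Preliminaries

Indices $a,b$ refer to $y$, indices $i,j$ to $z$, and $k,l,r$ to all coordinates. Repeated indices are summed. We split $|F|^2=F_{12}^2+|F_{yz}|^2+|F_{zz}|^2$ in the obvious way. Define
$$I=\langle\nabla u,\mathrm iu\rangle,\qquad \psi_{kl}=2\langle\mathrm i\nabla_ku,\nabla_lu\rangle,\qquad J=\psi+2wF=d(A+I),$$
$$Q_{kl}=\langle\nabla_ku,\nabla_lu\rangle+F_{kr}F_{lr},\qquad T_{kl}=e\,\delta_{kl}-2Q_{kl}.$$
The tensor $T$ is the stress-energy tensor. Differentiating the equations gives the standard identities [PS]
$$(-\Delta+|u|^2)w=|\nabla u|^2,\qquad(-\Delta+|u|^2)F=\psi,\qquad\operatorname{div}T=0.\tag{2.1}$$
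Every solution has $|u|\le1$. This follows from the Keller–Osserman bound, since $\Delta(|u|^2-1)\ge(|u|^2-1)^2$ where $|u|>1$; see also [DHP, §4].

Call a solution *admissible* if $\langle F,\eta\rangle\le w$ for every constant two-form $\eta$ whose skew matrix has operator norm at most one. At a given point we may choose $\eta=F/|F|$ or $\eta=\pm dy_1\wedge dy_2+F_{zz}/|F_{zz}|$, reading $0/0$ as $0$. So admissibility gives
$$|F|\le w,\qquad |F_{12}|+|F_{zz}|\le w.\tag{2.2}$$

**Lemma 1.** *A solution is admissible if $\Theta<\infty$, or if it is tempered and satisfies $(H_{1/2})$.*

*Proof.* We have $\langle\psi,\eta\rangle=\eta_{kl}\langle\mathrm i\nabla_ku,\nabla_lu\rangle\le|\nabla u|^2$. By (2.1), the function $g=(\langle F,\eta\rangle-w)_+$ satisfies $\Delta g\ge|u|^2g$ weakly. Also $g\le C|F|$.

If $\Theta<\infty$, the mean value inequality gives $g(x)^2\le CR^{-n}\int_{B_R(x)}|F|^2\to0$.

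In the second case, let $R\ge1$ and let $\zeta$ be a standard cutoff between $B_R$ and $B_{2R}$. Testing with $\zeta^2g$ gives
$$\int|d(\zeta g)|^2+|u|^2\zeta^2g^2\le CR^{-2}\int_{B_{2R}}g^2 .$$
In $B_{2R}$ we have $|u|>\beta$ wherever $|y_1|>h:=C\sqrt R$. Comparing $f(y_1)$ with $f(y_1+2h)$ gives the elementary inequality
$$\int f^2\le C\int_{|y_1|>h}f^2+Ch^2\int|\partial_1f|^2 .$$
Taking $f=\zeta g$ yields $\int_{B_R}g^2\le CR^{-1}\int_{B_{2R}}g^2$. Iterating this and using polynomial growth gives $g=0$. ∎

For the rest of this section the solution is admissible. Then $|u|\le1$ and $|F|\le\frac12$. Elliptic regularity in local Coulomb gauges bounds every covariant derivative of $u$ and $F$ by a constant depending only on $n$ and the order. In particular $e$ is bounded and Lipschitz, and admissible solutions form a compact class in $C^\infty_{\rm loc}$ modulo gauge.

The **partial energies** are
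$$e_\pm:=e\pm J_{12}=|\nabla_1u\mp\mathrm i\nabla_2u|^2+(w\pm F_{12})^2+|\nabla_zu|^2+|F_{yz}|^2+|F_{zz}|^2 .$$
If one of them vanishes identically, the solution is the pull-back of a solution of the Bogomolny equations on the $y$-plane. Indeed, in the gauge $z_iA_i=0$ the pair is invariant under dilations of $z$, so it is the pull-back of its restriction to $z=0$.

We also set
$$\kappa=Q_{ii}=|\nabla_zu|^2+|F_{yz}|^2+2|F_{zz}|^2,\qquad p=\tfrac12T_{aa}.$$
We identify $y$ and $z$ with the vectors $(y,0)$ and $(0,z)$. Let $K>0$ be the Green function of $1-\Delta$ on $\mathbb R^n$.

**Lemma 2.** *The following hold pointwise.*

1. $\kappa\le e_\pm\le2e$.
2. $p\ge\kappa$ and $p\ge(w+F_{12})(w-F_{12})\ge0$.
3. $0\le Q(X,X)\le e|X|^2$ for all $X$, and $\operatorname{tr}T\ge me$.
4. $2Q(y,y)\le|y|^2\big(e+\sqrt{2e\,e_-}\big)$.
5. $(1-\Delta)(w\pm F_{12})\ge e_\pm$, and $w\pm F_{12}\ge K*e_\pm$.

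*Proof.* Items 1–3 follow from the definition of $Q$, from (2.2), from $e_++e_-=2e$, and from the identities
$$e_\pm-\kappa=|\nabla_1u\mp\mathrm i\nabla_2u|^2+(w\pm F_{12})^2-|F_{zz}|^2,$$
$$p=|\nabla_zu|^2+|F_{zz}|^2+w^2-F_{12}^2=\kappa+w^2-|F|^2,$$
$$\operatorname{tr}T=me+2(w^2-|F|^2).$$
For item 4, rotate the $y$-plane so that $y$ points along the first axis. Since $2\sum_rF_{1r}^2\le|F|^2+w^2$,
$$2Q_{11}-e\le|\nabla_1u|^2-|\nabla_2u|^2=\langle\nabla_1u+\mathrm i\nabla_2u,\nabla_1u-\mathrm i\nabla_2u\rangle\le\sqrt{e_-e_+}.$$
For item 5, (2.1) gives $(1-\Delta)(w\pm F_{12})=e_\pm+w^2-|F|^2$. All these functions are bounded, so we may convolve with $K$. ∎

**Lemma 3.** *Let $\varphi$ be either $1$ or the squared distance to an affine $m$-plane. Then $r^{-m}\int_{B_r(x_0)}\varphi e$ is nondecreasing in $r$.*

*Proof.* Lemma 2(2), in coordinates adapted to the plane, gives $T:D^2\varphi\ge0$. For $0\le\Gamma\in C^{1,1}_c$, test $\operatorname{div}T=0$ with $\varphi D\Gamma-\Gamma D\varphi$. This gives $\int\varphi\,T:D^2\Gamma\ge0$.

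Given $r_1<r_2$, put $\rho=|x-x_0|$ and
$$\sigma(\rho)=\big(\max(\rho,r_1)^{-m}-r_2^{-m}\big)_+,\qquad\Gamma=\int_\rho^\infty s\,\sigma(s)\,ds .$$
By Lemma 2(3),
$$T:D^2\Gamma=-\sigma\operatorname{tr}T-\rho\sigma'\,T(\partial_\rho,\partial_\rho)\le-(m\sigma+\rho\sigma')e=m\big(r_2^{-m}1_{\rho<r_2}-r_1^{-m}1_{\rho<r_1}\big)e .$$
Multiplying by $\varphi$ and integrating proves the lemma. ∎

**Lemma 4.** *Let $d(x)=\operatorname{dist}(x,Z)$. Then $e\le C\exp(-\gamma d)$, where $C,\gamma>0$ depend only on $n$ and $\beta$. If $Z$ is empty, then $e\equiv0$.*

*Proof.* Off $Z$, put $\rho=|u|>\beta$ and $v=I/\rho^2$. Then
$$dv=-F,\qquad d^*F=\rho^2v,\qquad-\Delta\rho=(w-|v|^2)\rho,$$
and $e=|d\rho|^2+\rho^2|v|^2+|F|^2+w^2$. Also $w\le1-\rho\le2w$.

Let $E(r)=\int_{B_r(x)}e$ for $r<d(x)$. Pair the second equation with $v$ and the third with $1-\rho$. Integrating by parts gives
$$\int_{B_r(x)}|F|^2+\rho^2|v|^2\le CE'(r),$$
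$$\int_{B_r(x)}|d\rho|^2+w\rho(1-\rho)\le\int_{B_r(x)}|v|^2+CE'(r).$$
Hence $E\le CE'$. Since $E(r)\le Cr^n$, we get $E(1)\le Cr^n\exp(-r/C)$ for $1\le r<d(x)$. Finally, $e$ is bounded and Lipschitz, so $e(x)^{n+1}\le CE(1)$. ∎

Now assume $(H_\alpha)$ with $\alpha\le\frac12$. The function $|y|-C(1+|z|)^\alpha$ is Lipschitz and nonpositive on $Z$, so it is at most a constant times $d$. By Lemma 4, $e$ decays exponentially in $y$ outside the region in $(H_\alpha)$, and
$$\int_{\mathbb R^2}|y|^se\,dy\le C_s(1+|z|)^{(s+2)\alpha}\qquad(s\ge0).\tag{2.3}$$
Off $Z$ we have $A+I=d\arg u-2wI/|u|^2$. Stokes' theorem therefore gives $\int J_{12}\,dy=2\pi N$, where the degree $N$ is independent of $z$ by homotopy invariance. Thus
$$\int e_\pm\,dy=\int e\,dy\pm2\pi N.\tag{2.4}$$
After reflecting $y_2$ if necessary, **we assume $N\ge0$**.

The part of the cylinder $\{|z|<R\}$ where $|y|\le R^{3/4}$ lies in $B_{R+\sqrt R}$. The rest of the cylinder has energy $o(1)$. Hence
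$$\Theta-2\pi N=\lim_{R\to\infty}\frac1{\omega_mR^m}\int_{|z|<R}e_-\in[0,\infty].\tag{2.5}$$

## 3. A frequency function: proof of Theorem 2

Throughout this section the solution is tempered and satisfies $(H_\alpha)$ for all $\alpha>0$. It is admissible by Lemma 1. Put
$$G_t(z)=(4\pi t)^{-m/2}\exp(-|z|^2/4t),\qquad[f]=[f]_t=\int_{\mathbb R^n}fG_t\,dx .$$
Write $f(t)\prec t^s$ if $|f(t)|=O(t^{s+\varepsilon})$ as $t\to\infty$ for every $\varepsilon>0$. By (2.3),
$$\big[\,|y|^s(1+|z|^2/t)^{s'}e\,\big]\prec1\qquad(s,s'\ge0).\tag{3.1}$$

Define
$$\theta=t[e_-],\qquad v=t[e_--\kappa],\qquad q=t[p],\qquad H=[\,|y|^2e\,].$$
Lemma 2 gives
$$v\ge0,\qquad q\ge t[\kappa]\ge0,\qquad\theta\le q+v.\tag{3.2}$$

### 3.1 Three identities

Let $S=Q(z,z)/(2t)-\kappa$. Then
$$T_{ij}\partial_{ij}G_t=e\,\partial_tG_t-SG_t/t,\qquad|S|\le(1+|z|^2/t)\kappa .$$
Test $\operatorname{div}T=0$ with the vector fields $D_zG_t$, $G_t\,y$ and $|y|^2D_zG_t$. The integrations by parts are justified by (2.3). They give, respectively,
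$$\int T_{ij}\partial_{ij}G_t=0,\qquad2[p]+\frac{[Q(y,z)]}t=0,\qquad\int|y|^2T_{ij}\partial_{ij}G_t+\frac{2[Q(y,z)]}t=0 .$$
By (2.4), $[e_-]=[e]-2\pi N$. The three identities therefore become
$$t\frac d{dt}[e_-]=[S],\quad\text{or equivalently}\quad t\theta'=v+\tfrac12[Q(z,z)],\tag{3.3}$$
$$[Q(y,z)]=-2q,\tag{3.4}$$
$$tH'=4q+b,\qquad\text{where }b:=[\,|y|^2S\,].\tag{3.5}$$
Formula (3.3) is the monotonicity formula for the partial energy.

Differentiating $G_t$ directly and using (3.1) gives $tH'\prec1$. Since $\kappa\le2e$, we also have $b\prec1$. So (3.5) gives
$$q\prec1.\tag{3.6}$$
The Cauchy–Schwarz inequality now improves the bound on $b$:
$$|b|\le[\kappa]^{1/2}\big[\,2|y|^4(1+|z|^2/t)^2e\,\big]^{1/2}\prec t^{-1/2}.\tag{3.7}$$
So far we have not used the hypothesis $\Theta=2\pi N$.

### 3.2 An upper bound for the partial energy

Assume now that $\Theta=2\pi N$. Write $G_t$ as a superposition of normalized indicator functions of balls. Then (2.5) shows that $[e_-]_t\to0$ as $t\to\infty$.

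By (3.3), $\frac d{dt}[e_-]\ge-[\kappa]/t\ge-q/t^2$. Integrating from $t$ to $\infty$ and using (3.6), we obtain
$$\theta(t)\le t\int_t^\infty\frac{q(s)}{s^2}\,ds\prec1.\tag{3.8}$$

### 3.3 A lower bound for the partial energy

Suppose $e_-\not\equiv0$, so that $\theta>0$. Define
$$\widetilde H(t)=H(t)+1+\int_t^\infty b(s)\,\frac{ds}s .$$
By (3.5) and (3.7),
$$t\widetilde H'=4q,\qquad\widetilde H=H+1+o(1).$$
By Lemma 2(4), (3.1) and (3.8),
$$2[Q(y,y)]\le H+[\,2|y|^4e\,]^{1/2}[e_-]^{1/2}=H+o(1).$$
So there is $t_0$ such that $\widetilde H>0$ and $2[Q(y,y)]\le\widetilde H$ for $t\ge t_0$. Since $Q$ is positive semidefinite, (3.4) gives
$$4q^2\le[Q(y,y)]\,[Q(z,z)]\le\tfrac12\widetilde H\,[Q(z,z)].$$
Substituting this in (3.3), we get
$$t\theta'\ge v+\frac{4q^2}{\widetilde H}\qquad(t\ge t_0).\tag{3.9}$$

Define the frequency $\mathcal N=4\theta/\widetilde H$. By (3.9),
$$t\mathcal N'\ge\frac4{\widetilde H}\Big(v+\frac{4q(q-\theta)}{\widetilde H}\Big).$$
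The right side is nonnegative if $q\ge\theta$. If $q<\theta$, then (3.2) gives $4q(\theta-q)/\widetilde H\le\mathcal Nv$. Hence $\mathcal N'\ge0$ wherever $\mathcal N\le1$. It follows that
$$\mathcal N(t)\ge\delta:=\min\{1,\mathcal N(t_0)\}>0\qquad(t\ge t_0).$$

By (3.2), $\max(q,v)\ge\theta/2$. Returning to (3.9), we find
$$t\theta'\ge v+\delta q^2/\theta\ge\delta\theta/4 .$$
Thus $\theta(t)\ge\theta(t_0)(t/t_0)^{\delta/4}$, which contradicts (3.8).

Therefore $e_-\equiv0$. The slices have finite energy by (2.3), so Theorem 2 is proved. ∎

## 4. Excluding antivortices: proof of Theorem 1

The hypothesis implies $(H_\alpha)$ for all $\alpha>0$, so (3.6) holds. By Theorem 2 and (2.5), it suffices to prove that
$$R^{-m}\int_{\mathbb R^2\times[-R,R]^m}e_-\longrightarrow0\tag{4.1}$$
as $R\to\infty$ through the integers.

Choose $c'\in(c,1)$ and $\lambda>1$ with $\lambda c'<1$. The kernel $K$ is asymptotic to a positive multiple of $|x|^{-(n-1)/2}\exp(-|x|)$ at infinity. Hence $K(x)\ge C^{-1}\exp(-\lambda|x|)$ for all $x$.

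Put $L=c'\log R$. For large $R$, the hypothesis gives $d(y,z)\ge|y|/C$ whenever $|y|\ge L$ and $z\in[-R,R]^m$. By Lemma 4 there is $\sigma>0$ such that
$$\int_{|y|>L}e\,dy\le CR^{-\sigma}\qquad(z\in[-R,R]^m).\tag{4.2}$$

Tile $[-R,R]^m$ by unit cubes $U$, and put
$$a_\pm(U)=\int_{\{|y|\le L\}\times U}e_\pm .$$
On $\{|y|\le1\}\times U$, Lemma 2(5) gives
$$w\pm F_{12}\ge K*e_\pm\ge C^{-1}R^{-\lambda c'}a_\pm(U).$$
Multiply these two inequalities and use Lemma 2(2):
$$a_+(U)\,a_-(U)\le CR^{2\lambda c'}\int_{\mathbb R^2\times U}p .$$
Since $N\ge0$, (2.4) gives $\int_{\mathbb R^2\times U}e_-\le\int_{\mathbb R^2\times U}e_+$. With (4.2), this yields
$$\int_{\mathbb R^2\times U}e_-\le\min\{a_+(U),a_-(U)\}+CR^{-\sigma}\le CR^{\lambda c'}\Big(\int_{\mathbb R^2\times U}p\Big)^{1/2}+CR^{-\sigma}.$$

Now average over $U$ and apply the Cauchy–Schwarz inequality. Since $G_{R^2}\ge C^{-1}R^{-m}$ on $[-R,R]^m$, the left side of (4.1) is at most
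$$CR^{\lambda c'}[p]_{R^2}^{1/2}+CR^{-\sigma}=CR^{\lambda c'-1}q(R^2)^{1/2}+CR^{-\sigma}.$$
This tends to zero by (3.6), because $\lambda c'<1$. ∎

## 5. Proof of Theorem 3

The solution is admissible by Lemma 1, and $Z\ne\emptyset$ by Lemma 4. Translate so that $0\in Z$. Constants in this section may depend on $n$, $\beta$ and $\Theta$. We will show that $Z$ lies within bounded distance of an $m$-plane, so that Theorem 1 applies.

### 5.1 Blow-downs

Since $e$ is Lipschitz, there is $c_0>0$ such that
$$\int_{B_1(x)}e\ge c_0\qquad(x\in Z).\tag{5.1}$$
Lemma 3 gives $\Theta(x,r)\le\Theta$. So a maximal $2$-separated subset of $Z$ has at most $Cr^m$ points in $B_r$, for $r\ge1$. For $x\in B_r$, a nearest point of $Z$ lies in $B_{2r}$. Summing the bound of Lemma 4 over the separated set gives
$$\int_{B_r}(1+d)^4e\le Cr^m\qquad(r\ge1).\tag{5.2}$$

We use two known theorems.

* **Compactness** ([PS], in the local form of [DHP, Theorem 4.1 and Remark 4.2]). If $\Theta<\infty$ and $R_k\to\infty$, a subsequence of the measures $R_k^2e(R_kx)\,dx$ converges to $\mu=2\pi\|V\|$, where $V$ is a stationary integral $m$-varifold.
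* **Allard's theorem** [Si, §24]. There is $\tau(n)\in(0,1)$ with the following property. Suppose a stationary rectifiable $m$-varifold has density at least $1$ on its support, and mass ratio at most $1+\tau$ in a ball centred on its support. Then its support is a $C^1$ submanifold near the centre.

Any limit $\mu$ satisfies $\mu(B_r)=\Theta\omega_mr^m$ for all $r$, so it is a cone. By Lemmas 3 and 4 and (5.1), the sets $Z/R_k$ converge locally to $\operatorname{spt}\mu$ in the Hausdorff sense. Hence $\mu$ has density at least $\Theta_*>0$ on its support.

Apply Allard's theorem to $\mu/\Theta_*$. A cone that is $C^1$ at its vertex is a plane $P$, and the constancy theorem gives $\mu=\Theta\,\mathcal H^m|_P$. Consequently
$$a(R):=\min_P\ \max_{x\in Z\cap\overline B_R}\operatorname{dist}(x,P)=o(R),\tag{5.3}$$
where $P$ ranges over linear $m$-planes.

*Remark.* The bound $\Theta_*\ge2\pi$ holds whenever $0<\Theta<\infty$. To see this, choose $x_k\in Z$ with $\Theta(x_k,k)\le\Theta_*+1/k$. A limit of the solutions recentred at $x_k$ has positive density at infinity, at most $\Theta_*$. Its blow-down is a nonzero stationary integral cone, so that density is at least $2\pi$.

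### 5.2 A compactness lemma

The following is a version of Allard's strong constancy lemma [Al].

**Lemma 5.** *Let $f_k,X_k,Y_k$ be smooth on a ball in $\mathbb R^m$, with $Df_k=\operatorname{div}X_k+Y_k$. Suppose $f_k$ and $Y_k$ are bounded in $L^1$, and $X_k\to0$ in $L^1$. Then on any smaller concentric ball, a subsequence of $f_k$ converges in measure and in distributions to the same $L^1$ function.*

*Proof.* Multiplying by a cutoff, we may assume that all supports lie in a fixed compact set. This changes $Y_k$ only by terms bounded in $L^1$. With $\Gamma$ the fundamental solution of $\Delta$,
$$f_k=\partial_{ij}\Gamma*(X_k)_{ij}+\partial_j\Gamma*(Y_k)_j .$$
The first term tends to zero in distributions. It also tends to zero in measure, by the Calderón–Zygmund weak $(1,1)$ estimate. The second term is precompact in $L^1_{\rm loc}$, because $D\Gamma\in L^1_{\rm loc}$. ∎

### 5.3 Improvement of flatness

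**Proposition 6.** *There are $\delta\in(0,1)$ and $M<\infty$ such that $a(\delta R)\le\frac\delta2a(R)+M$ for all $R>0$.*

This implies Theorem 3. Indeed, $a(R)\le R$, so $k$ iterations give $a(R)\le2^{-k}R+2M$. Thus $a(R)\le2M$ for all $R$. Taking a limit of optimal planes, we find that $Z$ lies within distance $2M$ of a single plane. Theorem 1 then applies with $c=0$.

*Proof of Proposition 6.* We fix $\delta\le\frac1{24}$ at the end; the constants $C$ below do not depend on it. If no $M$ works, there are radii $R_k$ with
$$a(\delta R_k)>\tfrac\delta2h_k+k,\qquad h_k:=a(R_k).\tag{5.4}$$
Then $h_k\to\infty$ and $R_k\to\infty$, and $h_k/R_k\to0$ by (5.3). For each $k$, rotate so that an optimal plane is $\{y=0\}$. We drop the index $k$ from $R$ and $h$, and pass to subsequences freely.

On $B_{R/2}$ we have $|y|\le h+d$. So (5.2) gives
$$\int_{B_{R/2}}(1+|y|/h)^4e\le CR^m.\tag{5.5}$$

**Step 1: moments of the slices.** Let $\chi(y)=\chi_0(y/R)$, where $\chi_0$ is a fixed cutoff equal to $1$ on $B_{1/8}$ and supported in $B_{1/4}$. For $\varphi\in\{1,y_1,y_2,|y|^2\}$, put $\Phi(y)=\chi(y)\varphi(y/h)$. For $s\in B_{1/4}\subset\mathbb R^m$, define
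$$f^\varphi=\int\Phi e\,dy,\qquad X^\varphi_{ij}=2\int\Phi Q_{ij}\,dy,\qquad Y^\varphi_j=-2R\int\partial_a\Phi\,Q_{aj}\,dy,$$
with the integrands evaluated at $(y,Rs)$. In the variable $s$, the $z$- and $y$-components of $\operatorname{div}T=0$ give
$$\partial_jf^\varphi=\partial_iX_{ij}^\varphi+Y^\varphi_j,\qquad\partial_jY_j^\varphi=R^2\int\partial_{ab}\Phi\,T_{ab}\,dy .$$
On the support of $D\chi$ we have $d\ge R/8-h$. By Lemma 4, every term in which $\chi$ is differentiated tends to zero uniformly. Therefore
$$\Delta f^\varphi-\partial_{ij}X^\varphi_{ij}=\begin{cases}o(1),&\varphi=1,y_1,y_2,\\[2pt]4(R/h)^2\int\chi p\,dy+o(1),&\varphi=|y|^2.\end{cases}\tag{5.6}$$

By (5.5), $f^\varphi$ and $X^\varphi$ are bounded in $L^1(B_{1/4})$. Testing the second line of (5.6) with a cutoff gives
$$\int_{B_{1/5}}\int\chi\kappa\,dy\,ds\le\int_{B_{1/5}}\int\chi p\,dy\,ds\le C(h/R)^2.\tag{5.7}$$
Both $|Q_{ij}|$ and $|Q_{aj}|$ are at most $\sqrt{e\kappa}$. So (5.5), (5.7) and the Cauchy–Schwarz inequality give
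$$\|X^\varphi\|_{L^1(B_{1/5})}\le Ch/R\to0,\qquad\|Y^\varphi\|_{L^1(B_{1/5})}\le C .$$

By Lemma 5, along a subsequence each $f^\varphi$ converges on $B_{1/6}$, almost everywhere and in distributions. The limits are as follows.

* By §5.1 the rescaled energy measures converge to $\Theta\,\mathcal H^m|_{\{y=0\}}$, so $f^1\to\Theta$.
* By (5.6), $(f^{y_1},f^{y_2})\to\Theta g$, where $g:B_{1/6}\to\mathbb R^2$ is harmonic and $\|g\|_{L^1}\le C$.
* We denote the limit of $f^{|y|^2}$ by $f_\infty$.

**Step 2: $f_\infty=\Theta|g|^2$ almost everywhere.** By (5.7) we may assume that $\int\chi p\,dy\to0$ for almost every $s$. By (5.2) and Fatou's lemma, $\liminf_k\int\chi(1+d)^4e\,dy<\infty$ for almost every $s$.

Fix an $s$ with these two properties at which all four functions $f^\varphi$ converge. Pass to a subsequence, depending on $s$, along which
$$\int(1+d)^4\,d\nu_k\le C(s),\qquad\text{where }\nu_k:=\chi\,e(\cdot,Rs)\,dy.\tag{5.8}$$
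The total mass of $\nu_k$ tends to $\Theta$.

Suppose that $y_k\in\operatorname{spt}\chi$ and that $d(y_k,Rs)$ is bounded. Then $|y_k|\le h+O(1)$, so $\chi=1$ on any fixed disc about $y_k$ for large $k$. Recentre the solutions at $(y_k,Rs)$ and pass to a smooth limit. Points of $Z$ remain at bounded distance from the centres, so the limit has density at infinity at least $\Theta_*$.

The limit also has $p=0$ on the slice through the origin. By Lemma 2(2), one of $w\pm F_{12}$ vanishes at the origin. By Lemma 2(5), the corresponding partial energy vanishes identically. So the energy density of the limit is independent of $z$, and its slice energy equals its density at infinity. Along the subsequence, therefore,
$$\lim_{L\to\infty}\lim_{k\to\infty}\nu_k(B_L(y_k))\ge\Theta_* .$$

Since $2\Theta_*>\Theta$, two such sequences cannot drift arbitrarily far apart. Hence, for each $D$, the sets
$$\Omega_k(D)=\{y\in\operatorname{spt}\chi:\ d(y,Rs)\le D\}$$
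have diameter bounded independently of $k$. They increase with $D$, and by (5.8) they carry all but $C(s)D^{-4}$ of the mass of $\nu_k$.

Choose $y_k\in\Omega_k(D_0)$ for a fixed large $D_0$, and assume that $y_k/h\to\eta$. Since $h\to\infty$, the images of $\nu_k$ under $y\mapsto y/h$ converge to the point mass of weight $\Theta$ at $\eta$. Their fourth moments are bounded, by (5.8) and $|y|/h\le1+d$. So $f^\varphi(s)\to\Theta\varphi(\eta)$ for all four choices of $\varphi$. Thus $g(s)=\eta$ and $f_\infty(s)=\Theta|g(s)|^2$.

**Step 3: a better plane.** Let $\ell$ be the first-order Taylor polynomial of $g$ at $0$. Then $|g-\ell|\le C|s|^2$ on $B_{1/8}$. By Steps 1 and 2,
$$\int\chi\,|y/h-\ell(s)|^2e\,dy\longrightarrow\Theta|g-\ell|^2$$
in distributions on $B_{1/6}$.

Let $P'$ be the affine plane $\{y=h\ell(z/R)\}$. Testing with a cutoff between $B_{2\delta}$ and $B_{3\delta}$ gives, for large $k$,
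$$(\delta R)^{-m}\int_{B_{2\delta R}}\operatorname{dist}(x,P')^2e\le C\delta^4h^2 .$$
For $x_0\in Z\cap\overline B_{\delta R}$, apply Lemma 3 between the radii $1$ and $\delta R$, and use (5.1). This gives
$$c_0\big(\operatorname{dist}(x_0,P')-1\big)_+^2\le C\delta^4h^2 .$$
The estimate applies in particular to $x_0=0$. Translating $P'$ to pass through the origin, we conclude that $a(\delta R)\le C\delta^2h+2$.

If $\delta$ is chosen so that $C\delta\le\frac12$, this contradicts (5.4). ∎

## 6. No fixed power is allowed in Theorem 2

**Proposition 7.** *For every $n\ge4$ and $N\ge2$ there is a nonplanar tempered solution of degree $N$ that satisfies $(H_{1/N})$ and has $\Theta=2\pi N$.*

*Proof.* By taking products it suffices to treat $\mathbb R^4=\mathbb C^2$. We use the standard reduction of the vortex equations to a scalar equation [JT, Br]. Let
$$P=y^N-z,\qquad W=\sum_{k=0}^N\Delta^k|P|^2 .$$
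Each summand is nonnegative, and
$$W-\Delta W=|P|^2,\qquad4\le W-|P|^2\le C(1+|y|)^{2N-2}.$$
Hence $\Delta\log W\le1-|P|^2/W$. So $\log W$ is a supersolution of
$$\Delta f=1-|P|^2\exp(-f).\tag{6.1}$$

On $B_R$, the solution of $\Delta f=1$ with boundary values $\log W$ is a subsolution lying below $\log W$. So (6.1) has a solution $f_R\le\log W$ with these boundary values. The function $\log|P|^2-f_R$ cannot have a positive maximum, since its Laplacian would be positive there. Thus $f_R\ge\log|P|^2$ and $0\le\Delta f_R\le1$.

The averages of $\log|P|^2$ over unit balls are uniformly bounded below, so $f_R\ge-C$ on $B_{R-1}$. A subsequence therefore converges to an entire solution of (6.1) with
$$-C\le f\le\log W,\qquad0\le\Delta f\le1 .$$

Set
$$u=P\exp(-f/2),\qquad A=\tfrac12(\partial_1f\,dx_2-\partial_2f\,dx_1+\partial_3f\,dx_4-\partial_4f\,dx_3).$$
Then $\bar\partial_Au=0$, $F^{0,2}=0$ and $F_{12}+F_{34}=w$. These are the vortex equations, which imply the Euler–Lagrange equations [Br].

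The solution is tempered, by interior $W^{2,2}$ estimates for $f$. Its zero set is $\{y^N=z\}$, so it is nonplanar and has degree $N$. Since $|u|^2\ge|P|^2/W$, on $Z$ we have $|y^N-z|\le C(1+|y|)^{N-1}$. This gives $(H_{1/N})$.

Finally, $w-F_{12}=F_{34}=\frac12\Delta_zf$. Let $\zeta$ be a standard cutoff for $\{|y|\le R^{3/4},\,|z|\le R\}$. By Lemma 2(5),
$$\int\zeta e_-\le\tfrac12\int f\,\Delta_z(1-\Delta)\zeta\le CR^{3/2}\log R=o(R^2).$$
The rest of the cylinder $\{|z|<R\}$ has energy $o(1)$. So (2.5) gives $\Theta=2\pi N$. ∎
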